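\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*,itemsep=2pt}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
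\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Global exact controllability in arbitrary time for Schr\"odinger
equations with Lipschitz, subcubic and cubic nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that large states of semilinear Schr\"odinger equations can be
joined exactly, in any positive time, by localized additive controls.
Zhang and Li recently obtained this for Lipschitz nonlinearities under
a convex-phase condition, and in one dimension for growth up to a small
multiple of $|z|\log^{3/2}|z|$. We weaken both restrictions. For odd
nonlinearities of linear growth, a resolvent estimate replaces the
phase condition; it holds under geometric control, and for every
nonempty open subset of a closed negatively curved surface. Oddness can
be traded for unique continuation, which recovers the Lipschitz
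controllability result of Zhang and Li. The resolvent estimate also
suffices for $\lambda z\log|z|^2$ and for $\lambda|z|^{m-1}z$ with
$m<\min\{3,(n+1)/(n-1)\}$, between finite-energy states in every
dimension $n$. In one dimension we treat all subcubic powers with
arbitrary Lipschitz perturbations and $L^2$ states. Finally, the
focusing and defocusing cubic equations on a circle are globally
exactly controllable in $L^2$, in every positive time and from every
nonempty open set. This answers a question of Laurent on the existence
of a minimal control time.
\end{abstract}

\section{Introduction}

This paper concerns the exact control of semilinear Schr\"odinger
equations in a time that does not depend on the size of the states.
Let $\Om$ be the interior of a smooth compact connected Riemannian
manifold of dimension $n\geq1$, with or without boundary; a smooth
bounded domain of $\R^n$ is the basic example. Given a nonempty open set
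$\omega\subset\Om$ and $T>0$, write $Q=(0,T)\times\Om$ and
$Q_\omega=(0,T)\times\omega$. The control system is
\begin{equation}\label{eq:main}
 \begin{cases}
 i\partial_ty=\Delta y+f(y)+\one_\omega h&\text{in }Q,\\
 y=0&\text{on }(0,T)\times\partial\Om,\\
 y(0)=y_0&\text{in }\Om,
 \end{cases}
\end{equation}
and the task is to find $h\in L^2(Q_\omega;\C)$ for which $y(T)$ is a
given state $y_1$.

Zuazua~\cite{Zuazua} asked whether this is possible for globally
Lipschitz and logarithmically superlinear $f$. Zhang and Li~\cite{ZL}
gave a positive answer for Lipschitz $f$ under a convex-phase
condition, and for certain logarithmic $f$ when $n=1$. Three questions
remain.
\begin{enumerate}
\item[\textbf{(a)}] Can the phase condition be replaced by hypotheses
of the linear theory, such as the geometric control condition (GCC)?
\item[\textbf{(b)}] Can $f$ be superlinear when $n\geq2$, and can it
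grow faster than $|z|\log^{3/2}|z|$?
\item[\textbf{(c)}] Does the cubic equation on a circle have a positive
minimal control time for large data? This was left open by
Laurent~\cite[Introduction]{Laurent}.
\end{enumerate}

The obstacle is the same in all three. If $f(y)$ is treated as a
potential of size $L$ times $y$, one needs a Carleman estimate, hence
convexity, and one pays a cost $e^{CL^{2/3}}$, hence the exponent
$3/2$. We use the control instead to send a large oscillating wave
through the domain. The wave changes the equation satisfied by the
slow part of the state, and the new equation is easy to control.

Theorem~\ref{thm:linear} answers \textbf{(a)} for all $f$ with
sublinear circular means, in particular for odd $f$. It also contains
the controllability assertion of the main theorem of~\cite{ZL}.
Theorem~\ref{thm:super} answers \textbf{(b)} with power growth in every
dimension. Theorem~\ref{thm:cubic} shows that there is no minimal time
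in \textbf{(c)}.

\subsection{Comparison with existing works}

The closest work is~\cite{ZL}. Let $K_\omega$ be the closure of
$\Om\setminus\omega$ in $\overline\Om$. The phase condition used there
asks for a smooth real function $\psi$ such that, near $K_\omega$,
\begin{equation}\label{eq:phase}
 \nabla\psi\ne0,\qquad \operatorname{Hess}\psi>0,\qquad
 \partial_\nu\psi=0\ \text{on }\partial\Om.
\end{equation}
Under \eqref{eq:phase}, or for $n=1$, every Lipschitz $f$ is treated in
\cite[Theorem~1.4 and Proposition~1.11]{ZL}. For $n=1$,
\cite[Theorems~1.8 and~1.9]{ZL} allow an additional term such as
$\lambda z\log^\alpha(2+|z|^2)$, where either $\alpha<3/2$, or
$\alpha=3/2$ and $|\lambda|$ is small. These theorems come with bounds
on the control cost. Our method gives no such bounds.

For power nonlinearities and localized additive controls, the earlier
results known to us are local or need a long time. Rosier and
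Zhang~\cite{RZ} controlled small states of the one-dimensional cubic
equation. Laurent~\cite{Laurent} controlled arbitrary $L^2$ states, in
a time depending on their norms. The $H^1$ results of Dehman
et~al.~\cite{DGL} on surfaces and of Laurent~\cite{Laurent3} in
dimension three have the same feature, since they begin by stabilizing
the solution. Small-time global exact controllability was recently
obtained for bilinear controls by Nersesyan~\cite{Nersesyan} and by
Buffe et~al.~\cite{BDR}. There the controls are potentials that are not
confined to a small subset.

Resolvent estimates as a hypothesis for linear controllability go back
to Burq and Zworski~\cite{BZ}. They do not supply unique continuation
for time-dependent potentials. For the wave equation, Liao
et~al.~\cite{LLZ} showed that this property can fail under GCC.
Theorems~\ref{thm:linear}(ii) and~\ref{thm:super} use unique
continuation only for eigenfunctions.

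\subsection{Main results}

Put $H=L^2(\Om;\C)$, with norm $\|\cdot\|$. Let $A=-\Delta$, with the
Dirichlet condition if $\partial\Om\neq\varnothing$, and set
$U(t)=e^{itA}$ and $P=i\partial_t+A$. For $G\in L^2(Q)$, the equation
$Pv=G$ on $Q$ is meant in the mild sense: $v\in C([0,T];H)$ and
\[
 v(t)=U(t)v(0)-i\int_0^tU(t-t')G(t')\dd t'.
\]

\begin{assumption}\label{ass:res}
For each $0<\delta<1/2$ there are $C,\tau_0>0$ such that
\begin{equation}\label{eq:res}
 \|u\|\leq C\tau^{-\delta}\|(A-\tau)u\|+C\|u\|_{L^2(\omega)}
 \qquad(u\in D(A),\ \tau\geq\tau_0).
\end{equation}
\end{assumption}

\begin{assumption}\label{ass:ucp}
For every $T>0$, if $Pp\in L^2(Q)$, $|Pp|\leq C|p|$ almost everywhere
for some $C$, and $p=0$ on $Q_\omega$, then $p=0$.
\end{assumption}

\begin{definition}
System \eqref{eq:main} is \emph{globally exactly controllable} between
states of a set $H'\subset H$ if, for all $T>0$ and $y_0,y_1\in H'$,
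there are $h\in L^2(Q_\omega)$ and a mild solution $y$ of
\eqref{eq:main} with $f(y)\in L^2(Q)$ and $y(T)=y_1$.
\end{definition}

The circular mean of $f$ is
$\langle f\rangle(r)=\frac1{2\pi}\int_0^{2\pi}f(re^{i\theta})\dd\theta$.
It vanishes when $f$ is odd. Our first result concerns linear growth.

\begin{theorem}\label{thm:linear}
Let Assumption~\ref{ass:res} hold, and let $f:\C\to\C$ be continuous
with $|f(z)|\leq C(1+|z|)$. Suppose that either
\begin{enumerate}
\item Assumption~\ref{ass:ucp} holds, or
\item $\langle f\rangle(r)=o(r)$ as $r\to\infty$.
\end{enumerate}
Then \eqref{eq:main} is globally exactly controllable between states
of $H$.
\end{theorem}

\begin{example}\label{ex:geometry}
Assumption~\ref{ass:res} holds in the four cases below, and
Assumption~\ref{ass:ucp} holds in the first two; see
Appendix~\ref{app:geometry}.
\begin{enumerate}
\item The geometries of \cite{ZL}: condition \eqref{eq:phase} holds, or
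$n=1$ and $\omega$ is arbitrary.
\item $\Om\subset\R^n$, $x_0\notin\overline\Om$, and $\omega$ contains
the part in $\Om$ of a neighborhood of
$\Gamma=\{x\in\partial\Om:(x-x_0)\cdot\nu\geq0\}$.
\item The wave equation is observable from $\omega$ in some time, as it
is under GCC.
\item $\Om$ is a closed negatively curved surface and $\omega$ is
arbitrary.
\end{enumerate}
An annulus controlled from a thin collar of its outer circle falls
under (ii). It violates \eqref{eq:phase}, because $\nabla\psi$ would
vanish where $\psi$ is largest on the inner circle. Condition
\eqref{eq:phase} also fails whenever $\omega$ misses a closed geodesic.
\end{example}

For superlinear terms, put $m_1=3$ and $m_n=(n+1)/(n-1)$ for $n\geq2$.

\begin{assumption}\label{ass:f}
One has $f(z)=z\phi(|z|)+g(z)$, where $\phi:(0,\infty)\to\R$ and
$g:\C\to\C$ are continuous, $r\phi(r)\to0$ as $r\to0$, and, for some
$1\leq m<m_n$,
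\[
 r|\phi(r)|\leq C(1+r)^m,\qquad |g(z)|\leq C(1+|z|).
\]
\end{assumption}

Let $H_m$ be the set of $u\in H$ such that
$U(\cdot)u\in L^{2m}(J\times\Om)$ for all bounded intervals $J$. By
Sobolev's inequality, $H_m$ contains $D(A^{s/2})$ for
$s=\frac n2(1-\frac1m)<1$, and hence the energy space $D(A^{1/2})$.
Moreover $H_m=H$ if $m=1$, and also if $n=1$ and $m\leq2$, by
\eqref{eq:strichartz} below.

\begin{theorem}\label{thm:super}
Let Assumptions~\ref{ass:res} and~\ref{ass:f} hold, together with one
of the following:
\begin{enumerate}
\item $\langle f\rangle$ is bounded; for example, $g$ is odd or zero;
\item $\phi$ is unbounded at infinity, and for large $r$ it is locally
Lipschitz with $r|\phi'(r)|\leq C$;
\item $n=1$, and $|\phi(r)|$ is nondecreasing for large $r$ and tends
to infinity.
\end{enumerate}
Then \eqref{eq:main} is globally exactly controllable between states
of $H_m$, with $y\in L^{2m}(Q)$.
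\end{theorem}

\begin{remark}
Case (i) covers $\lambda|z|^{m-1}z$ for all $\lambda\in\R$ and
$1\leq m<m_n$, hence all subcubic powers when $n\leq2$. Case (ii)
covers $\lambda z\log|z|^2+g(z)$ for real $\lambda\ne0$ and any
Lipschitz $g$, in every dimension, with endpoints in $D(A^\eps)$ for
any $\eps>0$. Case (iii) covers $\lambda z\log^\alpha(2+|z|^2)+g(z)$
with $L^2$ endpoints, for all $\alpha>0$ and real $\lambda\neq0$. This
includes the large coefficients at $\alpha=3/2$ left open in~\cite{ZL}.
\end{remark}

In one dimension we obtain all $L^2$ endpoints and reach the cubic power.

\begin{theorem}\label{thm:cubic}
Let $n=1$ and $\lambda\in\R$. Suppose that either
\begin{enumerate}
\item $f(z)=\lambda|z|^{m-1}z+g(z)$ with $1<m<3$ and $g$ globally
Lipschitz; or
\item $f(z)=\lambda|z|^2z$, and $\Om$ is a circle, or $\Om$ is an
interval and $\omega$ contains a neighborhood in $\Om$ of each endpoint.
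\end{enumerate}
Then for all $T>0$ and $y_0,y_1\in H$ there is $h\in L^2(Q_\omega)$ for
which \eqref{eq:main} has a unique solution in $C([0,T];H)\cap L^4(Q)$,
and this solution satisfies $y(T)=y_1$.
\end{theorem}

\begin{remark}
(1) In Theorems~\ref{thm:linear} and~\ref{thm:super}, the control
determines the solution if $f$ is Lipschitz, if $f-\lambda z\log|z|^2$
is Lipschitz (by the inequality of Cazenave and Haraux~\cite{CH}), or
if $n=1$ and \eqref{eq:loclip} holds. Otherwise we assert only the
existence of a controlled solution.

(2) We do not decide the case $f(z)=|z|$ under GCC alone, nor the cubic
equation on an interval with an uncontrolled endpoint. The logarithmic
class of \cite{ZL} contains some oscillating $\phi$ which, when combined
with a non-odd $g$, fall outside Theorem~\ref{thm:super}.
\end{remark}

\subsection{Main idea of the proof}

\emph{1. A compact control operator.}
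The free group does not smooth, but a controlled solution can be
smoother than its source. From \eqref{eq:res} we build an operator that
sends a source to a controlled state with zero endpoints, and that is
compact from $L^2(Q)$ to $L^q(Q)$. Weakly small errors therefore have
strongly small effects. Smoothing by a strong localized damping is due
to Aloui~\cite{Aloui}; see \cite{AKV} for a case without GCC. We use a
damping of fractional order in time, followed by the
compactness--uniqueness argument of Bardos et~al.~\cite{BLR}.

\medskip
\emph{2. Averaging by a Gaussian wave.}
Adding to the state a high-frequency wave with Gaussian values of size
$R$ replaces $f$, up to a weakly small error, by its Gaussian average
$F_R$. If $f$ is odd and grows like $|z|^m$, then $F_R$ is linear up to
$O(R^{m-3}|z|^3)$. For $m<3$ the equation thus becomes linear as
$R\to\infty$. Its large coefficient is a real constant, which a phase
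factor removes. Smoothing a nonlinearity by a fast signal is known as
dither~\cite{ZS}, and the use of a large auxiliary trajectory from zero
to zero is Coron's return method~\cite{Coron}.

\medskip
\emph{3. Transport by a fast wave.}
Averaging leaves a cubic coefficient unchanged, so another mechanism is
needed. A wave of frequency $N$ and amplitude $\sqrt N\alpha(t)$
translates the slow part of the state by $2\lambda\int\alpha^2\dd t$.
It can therefore carry the state out of the uncontrolled set in any
given time. The effect is analogous to the position shift in soliton
collisions~\cite{ZakharovShabat}, but integrability is not used.

\subsection{Organization of the paper}

The compact control operator is constructed in Section~\ref{sec:linear}.
Theorems~\ref{thm:linear} and~\ref{thm:super} are proved in
Section~\ref{sec:subcubic}, and Theorem~\ref{thm:cubic} in
Section~\ref{sec:cubic}. Appendix~\ref{app:geometry} justifies
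Example~\ref{ex:geometry}.

\section{Compact control operators}\label{sec:linear}

In this section and the next, Assumption~\ref{ass:res} holds and $T$ is
fixed. We write $\|\cdot\|_q$ for the norm of $L^q(Q)$, and $(e_j)$ for
a real orthonormal eigenbasis, $Ae_j=\lambda_je_j$. Adjoints and
orthogonality refer to the real part of the scalar product. To solve the
equation in \eqref{eq:main}, it suffices that $Py$ and $f(y)$ belong to
$L^2(Q)$ and agree outside $\omega$; their difference is the control.
We shall use the time reversal $y\mapsto\overline{y(T-\cdot)}$. It
commutes with $P$ and replaces $f(z)$ by $\overline{f(\bar z)}$.

\subsection{Smoothing by the control}

Fix a finite $q\geq2$, with $q<2(n+1)/(n-1)$ if $n\geq2$. Choose
$0<\delta<1/2$ such that $q<q_\delta:=2(n+2\delta)/(n-2\delta)$.

\begin{lemma}\label{lem:compact}
The set of $v$ with $v(0)=0$ and $\|Pv\|_2+\|A^\delta v\|_2\leq1$ is
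relatively compact in $L^q(Q)$ and in $L^2(Q)$.
\end{lemma}

\begin{proof}
Let $v_j,G_j$ be the coefficients of $v$ and $G=Pv$. Then
$iv_j'+\lambda_jv_j=G_j$, so $|v_j(t)|^2\leq2\int_0^T|G_j||v_j|$.
Multiplying by $\lambda_j^\delta$ and summing gives
$\|A^{\delta/2}v(t)\|^2\leq2$. Also $\|v(t)\|\leq\sqrt T$. The set is
thus bounded in $L^\infty_tH^\delta_x\cap L^2_tH^{2\delta}_x$. By
interpolation it is bounded in
$L^{q_\delta}_tH_x^{\delta+2\delta/q_\delta}$, which embeds in
$L^{q_\delta}(Q)$ because $\delta+2\delta/q_\delta=n/2-n/q_\delta$.
Each $v_j$ is bounded in $H^1(0,T)$, and the high modes are uniformly
small in $L^2(Q)$. This gives compactness in $L^2(Q)$, and then in
$L^q(Q)$ by H\"older's inequality.
\end{proof}

\begin{lemma}\label{lem:causal}
There is a linear map $G\mapsto(v,h)$ on $L^2(Q)$ such that
\[
 Pv=G+\one_\omega h,\qquad v(0)=0,\qquad
 \|A^\delta v\|_2+\|h\|_{L^2(Q_\omega)}\leq C\|G\|_2 .
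\]
\end{lemma}

\begin{proof}
For $\Imag\tau<0$, let $M(\tau)=A-\tau+i\tau^\delta\one_\omega$, with
the principal power, and put $d=|\tau|^\delta$. If $M(\tau)u=F$, the
imaginary part of $\langle F,u\rangle$ gives
\begin{equation}\label{eq:imag}
 |\Imag\tau|\,\|u\|^2+\cos(\pi\delta)\,d\,\|u\|_{L^2(\omega)}^2
 \leq\|F\|\,\|u\|.
\end{equation}
The adjoint satisfies the same bound, so $M(\tau)^{-1}$ exists and is
holomorphic in $\tau$. We claim that
\begin{equation}\label{eq:damped}
 d\,\|u\|+\|A^\delta u\|\leq C\|F\|\qquad(\Imag\tau\leq-1).
\end{equation}
If $|\tau|$ is bounded or $|\Imag\tau|\geq d$, the first term is
controlled by \eqref{eq:imag}. Otherwise $|\Real\tau|\geq|\tau|/2$ is
large, and $\|(A-\Real\tau)u\|\leq2\|F\|+d\|u\|_{L^2(\omega)}$. We use
\eqref{eq:res} if $\Real\tau>0$, and $A\geq0$ if $\Real\tau<0$.
Together with \eqref{eq:imag}, this gives
\[
 \|u\|\leq Cd^{-1}\|F\|+C\|u\|_{L^2(\omega)}
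 \leq Cd^{-1}\|F\|+C\bigl(d^{-1}\|F\|\,\|u\|\bigr)^{1/2}.
\]
Hence $d\|u\|\leq C\|F\|$ in all cases. The equation then gives
$\|Au\|\leq C|\tau|^{1-\delta}\|F\|$, and
$\|A^\delta u\|\leq\|u\|^{1-\delta}\|Au\|^\delta$ completes the proof of
\eqref{eq:damped}.

Let $\hat G(\tau)=\int_0^Te^{-i\tau t}G(t)\dd t$, and set
$\hat v=M(\tau)^{-1}\hat G$ and $\hat h=-i\tau^\delta\hat v$. By
\eqref{eq:damped} and the Paley--Wiener theorem, these are the
transforms of functions that vanish for $t<0$, and $e^{-t}v$,
$e^{-t}A^\delta v$, $e^{-t}h$ have norm at most $C\|G\|_2$ in
$L^2(\R;H)$. The identity $(A-\tau)\hat v=\hat G+\one_\omega\hat h$,
read on each $e_j$, shows that $v$ is the mild solution with $v(0)=0$.
\end{proof}

\subsection{Zero initial and final states}

Let $\cV$ be the Hilbert space of functions with $v(0)=v(T)=0$ and
finite norm $(\|Pv\|_2^2+\|A^\delta v\|_2^2)^{1/2}$. Let $B(t,x)$ be a
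bounded measurable family of real-linear maps of $\C$, and define
\[
 \cL_B:\cV\times L^2(Q_\omega)\to L^2(Q),\qquad
 \cL_B(v,h)=Pv-Bv-\one_\omega h .
\]

\begin{proposition}\label{prop:onto}
If $B$ is constant, or if Assumption~\ref{ass:ucp} holds, then $\cL_B$
is onto. Consequently there is a bounded real-linear map
$\Lambda:L^2(Q)\to\cV$, compact into $L^q(Q)$, such that
$(P-B)\Lambda G=G$ outside $\omega$.
\end{proposition}

\begin{proof}
Given $G$, let $(v_+,h_+)$ come from Lemma~\ref{lem:causal}. Time
reversal gives a second pair $(v_-,h_-)$ with $v_-(T)=0$. For
$\eta=1-t/T$ and $(v,h)=\eta(v_+,h_+)+(1-\eta)(v_-,h_-)$, we have
$v\in\cV$ and
\[
 \cL_B(v,h)=G+i\eta'(v_+-v_-)-Bv.
\]
By Lemma~\ref{lem:compact}, the right side is a compact perturbation of
the identity applied to $G$. The range of $\cL_B$ is therefore closed
and of finite codimension. Its orthogonal complement is
\[
 \mathcal I_T=\{p:\ Pp=B^*p\text{ in }Q,\quad p=0\text{ on }Q_\omega\}.
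\]
One inclusion follows by testing with arbitrary $h$ and with
$v=\zeta(t)e_j$, $\zeta\in C_c^\infty(0,T)$. The other follows from
Green's formula for mild solutions. Under Assumption~\ref{ass:ucp},
$\mathcal I_T=\{0\}$.

Now let $B^*z=(a+ia')z+c\bar z$ be constant, with $a,a'\in\R$. Identify
each element of $\mathcal I_T$ with its initial value. These spaces are
finite dimensional for every $T>0$ and decrease as $T$ grows. Hence
$\mathcal I_{T_1}=\mathcal I_{T_2}=:\mathcal I$ for some
$T/2\leq T_1<T_2\leq T$. For $0\leq t\leq T_2-T_1$, the group of
$Pp=B^*p$ maps $\mathcal I_{T_2}$ into $\mathcal I_{T_1}$. Thus
$\mathcal I$ lies in $D(A)$ and is invariant under the generator
$\mathcal G=i(A-B^*)$. A direct calculation gives
\[
 (\mathcal G-a')^2=|c|^2-(A-a)^2 ,
\]
so $\mathcal I$ is invariant under the nonnegative symmetric operator
$(A-a)^2$. If $\mathcal I\ne\{0\}$, it contains $p\neq0$ with
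$(A-a)^2p=\kappa^2p$, $\kappa\in\R$. The function $(A-a+\kappa)p$ lies
in $\ker(A-a-\kappa)$ and vanishes on $\omega$. It is zero by elliptic
unique continuation. Then $p$ is itself an eigenfunction vanishing on
$\omega$, which is impossible. Therefore
$\mathcal I_T\subset\mathcal I=\{0\}$.

We take for $\Lambda$ the first component of the right inverse
$\cL_B^*(\cL_B\cL_B^*)^{-1}$. It is compact into $L^q(Q)$ by
Lemma~\ref{lem:compact}.
\end{proof}

\section{Subcubic exact controllability}\label{sec:subcubic}

For $y_0,y_1\in H_m$, with $m=1$ in Theorem~\ref{thm:linear}, put
\[
 y^*(t)=(1-t/T)\,U(t)y_0+(t/T)\,U(t-T)y_1 .
\]
This function has the required endpoints, $y^*\in L^{2m}(Q)$, and
$Py^*\in L^2(Q)$.

\subsection{Linear growth under unique continuation}

Proposition~\ref{prop:onto} supplies the compactness that is missing
from the fixed-point scheme discussed in~\cite{Zuazua}.

\begin{proof}[Proof of Theorem~\ref{thm:linear}\textup{(i)}]
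Write $f(z)=V(z)z+k(z)$ with $k(z)=f(z)/(1+|z|^2)$ and
$V(z)=\bar zk(z)$. Both functions are bounded and continuous. Let
$\iota(v,h)=v$, a compact map into $L^2(Q)$.

We claim that $\|p\|_2\leq C\|\cL_B^*p\|$, uniformly over complex
potentials $B$ with $|B|\leq\sup|V|$. Otherwise there are such $B_j$,
converging weak-$*$ to some $B$, and unit vectors $p_j$ with
\[
 \cL_{B_j}^*p_j=\cL_0^*p_j-\iota^*(\overline{B_j}p_j)\to0.
\]
Since $\iota^*$ is compact and $\cL_0^*$ is bounded below, a subsequence
of $p_j$ converges strongly to a unit vector $p$. Then $\cL_B^*p=0$,
contrary to Proposition~\ref{prop:onto}.

The operators $\Lambda_B=\iota\cL_B^*(\cL_B\cL_B^*)^{-1}$ are thus
uniformly bounded into $\cV$. If $B_j\to B$ boundedly and in measure,
then $B_j\iota\to B\iota$ in norm, because $\iota$ is compact, and so
$\Lambda_{B_j}\to\Lambda_B$. It follows that
\[
 v\longmapsto\Lambda_{V(y^*+v)}\bigl[V(y^*+v)y^*+k(y^*+v)-Py^*\bigr]
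\]
is continuous on $L^2(Q)$ and has relatively compact range. Schauder's
theorem gives a fixed point $v\in\cV$. The state $y=y^*+v$ satisfies
$Py=f(y)$ outside $\omega$.
\end{proof}

\subsection{Gaussian waves}

From now on $f$ satisfies Assumption~\ref{ass:f}. In
Theorem~\ref{thm:linear}(ii) we take $\phi=0$ and $m=1$. Let
$\mathrm d\gamma=\pi^{-1}e^{-|\xi|^2}\mathrm d\xi$ on $\C$, and define
\[
 F_\sigma(z)=\int_\C f(z+\sigma\xi)\dd\gamma(\xi),\qquad\sigma\geq0.
\]

\begin{lemma}\label{lem:waves}
There are solutions $w_j$ of $Pw_j=0$, bounded in $L^6(Q)$ and weakly
convergent to zero, with the following property. If
$\sigma\in L^\infty(0,T)$ is nonnegative and $Z_j\to Z$ in $L^{2m}(Q)$,
then
\begin{equation}\label{eq:young}
 f(Z_j+\sigma w_j)\rightharpoonup F_\sigma(Z)\quad\text{in }L^2(Q).
\end{equation}
\end{lemma}

\begin{proof}
Let $\xi_l$ be independent random variables with law $\gamma$. For
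$0<\eps\leq1$, set
\[
 w^\eps(t,x)=(4\pi\eps)^{n/4}\sum_l\xi_l\,
 e^{-\eps\lambda_l/2}e^{it\lambda_l}e_l(x).
\]
For each $t$ this is a circular complex Gaussian field with covariance
$(4\pi\eps)^{n/2}p_\eps(x,x')$, where $p_\eps$ is the heat kernel of
$A$. By the short-time asymptotics of the heat kernel, the covariance
is uniformly bounded. At interior points it tends to $1$ if $x=x'$, and
to $0$ if $x\ne x'$. Hence $\mathbb E\|w^\eps\|_6^6\leq C_0$, and for
$x\ne x'$ the law of $(w^\eps(t,x),w^\eps(t,x'))$ tends to
$\gamma\otimes\gamma$.

Let $\Phi\in C_0(\C)$, $\Phi^\circ=\Phi-\int\Phi\dd\gamma$ and
$\theta\in L^\infty(Q)$. Expanding the square as a double integral over
$\Om$ and using dominated convergence, we obtain
\[
 \mathbb E\Bigl|\int_Q\theta\,\Phi^\circ(w^\eps)\Bigr|^2
 \leq T\int_0^T\mathbb E\Bigl|\int_\Om\theta\,\Phi^\circ(w^\eps)\dd x
 \Bigr|^2\dd t\longrightarrow0 .
\]
Take a sequence of such pairs $(\Phi,\theta)$ that is dense in
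$C_0(\C)\times L^1(Q)$. By Markov's inequality, for each $j$ there are
$\eps$ and a sample $w_j$ of $w^\eps$ for which $\|w_j\|_6^6\leq2C_0$
and the first $j$ of these integrals have modulus at most $1/j$. Thus
\begin{equation}\label{eq:law}
 \Phi(w_j)\overset{*}{\rightharpoonup}\int\Phi\dd\gamma
 \quad\text{in }L^\infty(Q),\qquad\Phi\in C_0(\C).
\end{equation}

Since $2m\leq6$, the left side of \eqref{eq:young} is bounded in
$L^2(Q)$, and it suffices to test it against bounded functions. The set
where $|Z_j+\sigma w_j|$ is large has uniformly small measure, so we may
truncate $f$ to have compact support. By uniform continuity we may then
replace $Z_j$ by $Z$, and $Z,\sigma$ by simple functions. In that case
\eqref{eq:young} follows from \eqref{eq:law}. The same argument with
$f(z)=z$ gives $w_j\rightharpoonup0$.
\end{proof}

\subsection{The averaged nonlinearity}

Put $m'=3$ if $n=1$, and fix $m'\in(m,m_n)$ otherwise. Let
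$m''=\min\{m',2\}$. We apply Section~\ref{sec:linear} with $q=2m'$.
For $R\geq1$, define
\begin{gather*}
 c_R=\frac1R\int\langle f\rangle(R|\xi|)\dd\gamma,\qquad
 \ell_R=\int|\xi|^2\phi(R|\xi|)\dd\gamma\in\R,\\
 \beta_R=\sup_{r>0}\frac{r|\phi(Rr)-\ell_R|}{(1+r)^{m'}} .
\end{gather*}
Since $\int|\xi|^2\dd\gamma=1$, for every real $\ell$ we have
\begin{equation}\label{eq:beta}
 |\ell_R-\ell|+\beta_R
 \leq C\sup_{r>0}\frac{r|\phi(Rr)-\ell|}{(1+r)^{m'}} .
\end{equation}

\begin{lemma}\label{lem:expansion}
For $R\geq1$ one has $F_R(z)=Rc_R+(\ell_R+L_R)z+\mathcal E_R(z)$. The
numbers $c_R$ and the real-linear maps $L_R$ are uniformly bounded,
and, with $C$ independent of $R$,
\begin{equation}\label{eq:remainder}
 |\mathcal E_R(z)|\leq C(|z|+|z|^m),\qquad
 |\mathcal E_R(z)|\leq CR\bigl(|z/R|^{m''}+\beta_R|z/R|^{m'}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $|u(\zeta)|\leq K(1+|\zeta|)^a$ on $\C$, with
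$1\leq a\leq3$. Then $u*\gamma$ has the same growth, and its derivatives
up to order three are at most $CK$ on the unit disk. The remainder of
its first-order Taylor expansion at zero is therefore at most
$CK|\zeta|^a$ on all of $\C$, provided that $a\leq2$ or $u$ is odd.

We have $F_R(R\zeta)=R\,((u_1+u_2)*\gamma)(\zeta)$, where
$u_1(\zeta)=g(R\zeta)/R$ and $u_2(\zeta)=\zeta\phi(R|\zeta|)$. For $u_1$
we use $K=C$, with $a=1$ and with $a=m''$. Its Taylor polynomial is
$c_R+L_R\zeta$, since $\langle g\rangle=\langle f\rangle$. The function
$u_2$ is odd, and the differential of $u_2*\gamma$ at zero is
\[
 \zeta\longmapsto\int\xi\phi(R|\xi|)\,2\Real(\bar\xi\zeta)\dd\gamma
 =\ell_R\zeta .
\]
We apply the remainder bound to $u_2$ with $K=CR^{m-1}$, $a=m$. We also
apply it to $u_2(\zeta)-\ell_R\zeta$, which has the same remainder, with
$K=\beta_R$, $a=m'$. This gives \eqref{eq:remainder}.
\end{proof}

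The next lemma selects the amplitudes and removes the constant $Rc_R$.
It is the only place where the alternative hypotheses on $f$ are used.

\begin{lemma}\label{lem:amplitudes}
Assume the hypotheses of Theorem~\ref{thm:linear}\textup{(ii)} or of
Theorem~\ref{thm:super}. There are $R_k\to\infty$,
$b_k\in(2\pi/T)\Z$, a constant real-linear map $B$, and $a_k\in\cV$
such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item the maps $B_k(t)z=e^{ib_kt}(\ell_{R_k}+L_{R_k})(e^{-ib_kt}z)-b_kz$
are uniformly bounded and converge weak-$*$ to $B$ on $(0,T)$;
\item $(P-B)a_k=c_{R_k}e^{ib_kt}$ outside $\omega$;
\item $(1+\beta_{R_k})\eps_k^{m'-1}\to0$, where
$\eps_k=\|a_k\|_q+1/R_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Any sequence $R_k\to\infty$ has a subsequence satisfying (a). If
$\ell_{R_k}$ is bounded, take $b_k=0$. Otherwise we may assume
$|\ell_{R_k}|\to\infty$, and we let $b_k$ be a point of $(2\pi/T)\Z$
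nearest to $\ell_{R_k}$. Then
$B_k(t)z=\alpha_kz+\alpha_k'e^{2ib_kt}\bar z$ with bounded constants
$\alpha_k,\alpha_k'$, and the second term tends weak-$*$ to zero. Let
$\Lambda$ be the operator of Proposition~\ref{prop:onto} for the limit
$B$. Except in the last case below, we take
$a_k=\Lambda(c_{R_k}e^{ib_kt})$, so that (b) holds. We now choose $R_k$
and check (c), dropping the index $k$.

\emph{Theorem~\ref{thm:linear}\textup{(ii)}.} Here $\beta_R=0$, and
$c_R\to0$ by dominated convergence. Thus $\eps\to0$.

\emph{Theorem~\ref{thm:super}\textup{(i)}.} Here $\eps\leq C/R$, and
$\beta_R\leq CR^{m-1}$ by \eqref{eq:beta} with $\ell=0$. The quantity in
(c) is $O(R^{m-m'})$.

\emph{Theorem~\ref{thm:super}\textup{(ii)}.} Choose $R_k$ with
$|\phi(R_k)|\to\infty$. Suppose the derivative bound holds on
$[r_0,\infty)$. Then $r|\phi(Rr)-\phi(R)|$ is at most $Cr|\log r|$ for
$Rr\geq r_0$, and at most $C(1+\log R)/R$ for $Rr<r_0$. By
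\eqref{eq:beta}, $\beta_R$ and $\ell_R-\phi(R)$ are bounded. Hence
$|b|\to\infty$ and $c_Re^{ibt}\rightharpoonup0$. Compactness of
$\Lambda$ gives $\eps\to0$.

\emph{Theorem~\ref{thm:super}\textup{(iii)}.} Since
$r^{-2}|\phi(r)|\to0$, we can let $R_k$ maximize this function on
$[k,\infty)$. With monotonicity, this gives
$r|\phi(Rr)|\leq C|\phi(R)|(1+r)^3$ for all $r>0$. As $\phi$ has one sign
near infinity, we also have $|\ell_R|\geq c|\phi(R)|-C$. Therefore
\[
 |b|\to\infty,\qquad\beta_R\leq C|b|,\qquad |b|=o(R^2).
\]
Since $m'=3$, it remains to solve (b) with $\|a\|_q=o(|b|^{-1/2})$.

There is $\psi\in D(A)$ with $|\psi|\leq2/|b|$ and $(A-b)\psi=1$ outside
$\omega$. On a circle, take $\psi=-1/b$. On an interval $(0,l)$, take
\[
 \psi(x)=-b^{-1}\bigl[1-\chi(x)e(x)-(1-\chi(x))e(l-x)\bigr].
\]
Here $e(x)=\cos(\sqrt b\,x)$ if $b>0$, $e(x)=e^{-\sqrt{|b|}\,x}$ if
$b<0$, and $\chi$ decreases smoothly from $1$ to $0$ within a
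subinterval of $\omega$. Put $\eta(t)=\min\{1,|b|t,|b|(T-t)\}$ and
$a^0=c_R\eta e^{ibt}\psi\in\cV$. Outside $\omega$,
\[
 (P-B)a^0=c_Re^{ibt}-G,\qquad
 G:=c_Re^{ibt}(1-\eta-i\eta'\psi)+Ba^0 .
\]
We have $|G|\leq C\one_{\{\eta<1\}}+C/|b|$, and $\{\eta<1\}$ has length
$2/|b|$. Thus $|b|^{1/2}G$ is bounded in $L^2(Q)$ and tends to zero in
$L^1(Q)$, hence weakly in $L^2(Q)$. By compactness,
$|b|^{1/2}\|\Lambda G\|_q\to0$. We take $a=a^0+\Lambda G$.
\end{proof}

\subsection{Arbitrary endpoints}

Keep the map $B$ of Lemma~\ref{lem:amplitudes} and its operator
$\Lambda$. Let $\mathbb B$ be the closed unit ball of $L^q(Q)$. Call a
map $\cN:\mathbb B\to L^2(Q)$ \emph{admissible} if
\[
 v\neq\theta\Lambda\cN(v)\qquad(\|v\|_q=1,\ 0\leq\theta\leq1).
\]
If $\cN$ is bounded, continuous and admissible, then $\Lambda\cN$ has a
fixed point by the Leray--Schauder theorem.

\begin{lemma}\label{lem:stability}
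Let $\cN$ be admissible and let $\cN_j:\mathbb B\to L^2(Q)$ be uniformly
bounded. Suppose that $\cN_j(v_j)\rightharpoonup\cN(v)$ whenever
$v_j\to v$ in $\mathbb B$. Then $\cN_j$ is admissible for large $j$.
\end{lemma}

\begin{proof}
Otherwise $v_j=\theta_j\Lambda\cN_j(v_j)$ and $\|v_j\|_q=1$ along a
subsequence. By compactness of $\Lambda$, we may assume that $v_j\to v$
and $\theta_j\to\theta$. In the limit, $v=\theta\Lambda\cN(v)$ and
$\|v\|_q=1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:linear}\textup{(ii)}
and~\ref{thm:super}]
Set $\rho_k=M_kR_k\eps_k$, where $M_k\to\infty$. If $M_k$ grows slowly
enough, Lemma~\ref{lem:amplitudes}(c) gives
\begin{equation}\label{eq:rho}
 \rho_k\to\infty,\qquad \frac{R_k\|a_k\|_q}{\rho_k}\to0,\qquad
 (1+\beta_{R_k})\Bigl(\frac{\rho_k}{R_k}\Bigr)^{m'-1}\to0 .
\end{equation}
We drop the index $k$ from $R,b,a,\rho$. For $v\in\mathbb B$, put
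$z=y^*+Ra+\rho v$. Given a map $\mathcal F:L^{2m}(Q)\to L^2(Q)$, define
\[
 \cN_k[\mathcal F](v)=\rho^{-1}\Bigl\{e^{ibt}
 \bigl(\mathcal F(e^{-ibt}z)-Rc_R\bigr)-(b+B)z-(P-B)y^*\Bigr\}.
\]
Suppose that $v=\Lambda\cN_k[\mathcal F](v)$, and let $Z=e^{-ibt}z$.
We have $PZ=e^{-ibt}(P+b)z$ and $e^{-ibT}=1$. By
Lemma~\ref{lem:amplitudes}(b), it follows that
\begin{equation}\label{eq:Z}
 PZ=\mathcal F(Z)\ \text{outside }\omega,\qquad Z(0)=y_0,\quad Z(T)=y_1.
\end{equation}
We apply Lemma~\ref{lem:stability} three times.

\emph{Step 1. The amplitude.} By Lemma~\ref{lem:expansion},
\[
 \cN_k[F_R](v)=(B_k-B)\frac z\rho
 +\frac{e^{ibt}\mathcal E_R(e^{-ibt}z)}\rho-\frac{(P-B)y^*}\rho .
\]
Let $u=Ra+\rho v$, so that $\|u\|_q\leq2\rho$ for large $k$. We use the
first bound in \eqref{eq:remainder} where $|u|\leq|y^*|$, and the second
elsewhere. Since $2m''\leq2m'=q$,
\[
 \rho^{-1}\|\mathcal E_R(e^{-ibt}z)\|_2
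 \leq C\rho^{-1}+C(\rho/R)^{m''-1}+C\beta_R(\rho/R)^{m'-1}.
\]
This tends to zero by \eqref{eq:rho}, and the maps $\cN_k[F_R]$ are
uniformly bounded. If $v_k\to v$, then $z/\rho\to v$ in $L^2(Q)$, so
$(B_k-B)z/\rho\rightharpoonup0$. The limit map is thus zero, which is
admissible. We fix $k$ so that $\cN_k[F_R]$ is admissible.

\emph{Step 2. The time cutoff.} Let $\chi_j\in C_c^\infty((0,T);[0,1])$
tend to $1$ pointwise. If $Z_j\to Z$ in $L^{2m}(Q)$, then
$F_{R\chi_j}(Z_j)$ is bounded in $L^2(Q)$ and tends to $F_R(Z)$ in
measure, hence weakly. We can therefore fix $\chi=\chi_j$ so that
$\cN_k[F_{R\chi}]$ is admissible.

\emph{Step 3. The wave.} With $w_j$ from Lemma~\ref{lem:waves}, let
\[
 \mathcal F_j(Z)=f(Z+R\chi w_j)-iR\chi'w_j .
\]
These maps are continuous, and uniformly bounded on bounded subsets of
$L^{2m}(Q)$. By Lemmas~\ref{lem:waves} and~\ref{lem:stability},
$\cN_k[\mathcal F_j]$ is admissible for some $j$. The Leray--Schauder
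theorem gives $Z$ satisfying \eqref{eq:Z} with $\mathcal F=\mathcal F_j$.
Set $y=Z+R\chi w_j\in L^{2m}(Q)$. Since $P(\chi w_j)=i\chi'w_j$, we have
$Py=f(y)$ outside $\omega$, and both sides belong to $L^2(Q)$. Finally,
$y(0)=y_0$ and $y(T)=y_1$.
\end{proof}

\section{Power nonlinearities in one dimension}\label{sec:cubic}

\subsection{Reachable states in short time}

Let $n=1$. If $T\leq1$ and $Pv=G_1+G_2$, then
\begin{equation}\label{eq:strichartz}
 \|v\|_{C([0,T];H)}+\|v\|_4
 \leq C\bigl(\|v(0)\|+\|G_1\|_{4/3}+\|G_2\|_{L^1(0,T;H)}\bigr),
\end{equation}
with $C$ independent of $T$. On a circle this follows from Bourgain's
$L^4$ estimate~\cite{Bourgain} and its dual, and on an interval by odd
reflection. The estimate also defines the Duhamel integral of an
$L^{4/3}$ source. The nonlinearities of Theorem~\ref{thm:cubic} satisfy
\begin{equation}\label{eq:loclip}
 |f(z)-f(z')|\leq C(1+|z|+|z'|)^2|z-z'|.
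\end{equation}
By \eqref{eq:strichartz} and contraction, solutions in $C_tH\cap L^4$
exist locally and are unique.

\begin{lemma}\label{lem:reach}
Assume \eqref{eq:loclip}, and let $u$ be the uncontrolled solution
starting from $y_0\in H$. For all sufficiently small $T>0$:
\begin{enumerate}
\item some finite sum of eigenfunctions is reachable from $y_0$ at
time $T$;
\item if $f(z)=\lambda|z|^2z$ and $y_0$ is a finite sum of
eigenfunctions, the states reachable at time $T$ contain a neighborhood
of $u(T)$ in $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
For small $T$ and $\eps$, each control with $\|h\|_{L^1H}\leq\eps$
produces a solution on $[0,T]$. Its final state is
\[
 E(h)=u(T)-i\int_0^TU(T-t)\one_\omega h(t)\dd t+J(h),
\]
where $J(0)=0$. By \eqref{eq:strichartz} and \eqref{eq:loclip}, $J$ has
Lipschitz constant at most $C(\|1+|u|\|_4+\eps)^2$ for the $L^1H$ norm.

Fix $a\in C_c^\infty(\omega)$ with mean value $1$ on $\Om$. For
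$\varphi\in H$, let $h_\varphi=iT^{-1}aU(t-T)\varphi$. Then
$\|h_\varphi\|_{L^1H}\leq\|\varphi\|\sup|a|$, independently of $T$, and
\[
 E(h_\varphi)=u(T)+\varphi+K\varphi+J(h_\varphi),\qquad
 I+K:=\frac1T\int_0^TU(t)aU(-t)\dd t .
\]
The operator $K$ is compact. To see this, reduce to $\R/2\pi\Z$ by
scaling and, on an interval, by reflecting states oddly and $a$ evenly.
Then
\[
 Ke^{ikx}=\sum_{j\neq0}\hat a(j)
 \Bigl(\frac1T\int_0^Te^{it(j^2+2jk)}\dd t\Bigr)e^{i(k+j)x}.
\]
The $j$th term is a weighted shift of norm at most $|\hat a(j)|$, whose
weights tend to zero as $|k|\to\infty$, and $\sum|\hat a(j)|<\infty$.

For small $T$ and $\eps$, the map $\varphi\mapsto J(h_\varphi)$ is
$\frac14$-Lipschitz on a ball $\|\varphi\|\leq\eps'$. Let $\Pi$ remove
finitely many modes, so that $\|\Pi K\|\leq\frac14$ and
$\|\Pi u(T)\|\leq\eps'/2$. Then
$\varphi\mapsto-\Pi(u(T)+K\varphi+J(h_\varphi))$ is a contraction of
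this ball. Its fixed point satisfies $\Pi E(h_\varphi)=0$, which
proves (i).

In case (ii), $u$ is smooth. By the implicit function theorem, $E$ is
$C^1$ in the real sense near $0\in L^2(Q_\omega)$. Moreover,
$DE(0)h=v(T)$, where
\[
 Pv=Bv+\one_\omega h,\qquad v(0)=0,\qquad
 Bv=\lambda(2|u|^2v+u^2\bar v).
\]
The map $\varphi\mapsto DE(0)h_\varphi$ differs from $I+K$ by an operator
of norm at most $\frac14$, so it is Fredholm. Thus $DE(0)$ has closed
range. Let $\psi$ be orthogonal to this range, and solve $Pp=Bp$ with
$p(T)=i\psi$. Since $B^*=B$, Green's formula gives
$\Real\int_{Q_\omega}h\bar p=\Real\langle v(T),\psi\rangle=0$ for all
$h$. Hence $p=0$ on $Q_\omega$. Assumption~\ref{ass:ucp} holds for
$n=1$, so $\psi=0$. Therefore $DE(0)$ is onto, and (ii) follows from
the local surjectivity theorem.
\end{proof}

\subsection{Transport by a fast wave}

Let $I=(0,2\pi)$. In the next statement no boundary condition is imposed.

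\begin{proposition}\label{prop:sweep}
Let $\lambda\neq0$ be real, $T>0$, $\eta>0$ and $u_0\in C_c^\infty(I)$.
There is
\[
 Y\in C([0,T];L^2(I))\cap L^2(0,T;H^1(I))\cap L^6((0,T)\times I)
\]
such that $i\partial_tY-\partial_x^2Y=\lambda|Y|^2Y$ in distributions
on $(0,T)\times I$, and
\[
 \|Y(0)-u_0\|_{L^2(I)}<\eta,\qquad\|Y(T)\|_{L^2(I)}<\eta .
\]
\end{proposition}

In this subsection $P$ is the differential operator
$i\partial_t-\partial_x^2$. Let $u$ be the global smooth solution of
$Pu=\lambda|u|^2u$ on the line with $u(0)=u_0$. For real
$\alpha\in C_c^\infty(0,T)$, put $X(t)=2\lambda\int_0^t\alpha^2$. Since
$u(T)\in L^2(\R)$, we can fix $\alpha$ with $|X(T)|$ so large that
\begin{equation}\label{eq:far}
 \|u(T,\cdot-X(T))\|_{L^2(I)}<\eta .
\end{equation}
Define, by the Avron--Herbst change of frame~\cite{AH},
\[
 z(t,x)=\exp\Bigl(-i\lambda\alpha(t)^2x
 +\frac{i\lambda^2}2\int_0^t\alpha^4\Bigr)\,u(t,x-X(t)).
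\]
Then $z(0)=u_0$, and differentiation gives
\begin{equation}\label{eq:z}
 Pz=\lambda\bigl(2\alpha\alpha'x+\tfrac\lambda2\alpha^4+|z|^2\bigr)z .
\end{equation}
For a large integer $N$, let
\[
 \mathrm e=\exp i\bigl(Nx+N^2t+\tfrac12NX(t)\bigr).
\]
We have $P(e^{-iNX}W)=e^{-iNX}(P+2\lambda N\alpha^2)W$, so we introduce
the residual
\[
 \mathcal R(W)=(P+2\lambda N\alpha^2)W-\lambda|W|^2W .
\]

\begin{lemma}\label{lem:wkb}
There are smooth functions $W=W_N$ on $\R^2$ such that, uniformly on
compact sets,
\[
 W=\sqrt N\alpha\,\mathrm e+z+O(N^{-1/2}),\qquad
 \mathcal R(W)=O(N^{-1}).
\]
\end{lemma}

\begin{proof}
Put $\eps=N^{-1/2}$. For $j\in\Z$ and smooth $c(t,x)$,
\begin{equation}\label{eq:harmonic}
 (P+2\lambda N\alpha^2)(c\,\mathrm e^j)
 =\Bigl[\eps^{-4}(j^2-j)c
 +\eps^{-2}\bigl((2-j)\lambda\alpha^2c-2ij\partial_xc\bigr)+Pc\Bigr]
 \mathrm e^j .
\end{equation}
Let $\mathcal Ta=-2i\partial_xa-2\lambda\alpha^2\Real a$. For smooth
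$F$, the equation $\mathcal Ta=F$ with $a(t,0)=0$ has a smooth solution:
its imaginary part determines $\Real a$, and its real part then
determines $\Imag a$. Let $a$ be this solution for
$F=2\lambda\alpha|z|^2-i\alpha'$. Then $\Real a=x\alpha'/2$. Set
\[
 W^0=\eps^{-1}\alpha\,\mathrm e+z+\eps a\,\mathrm e
 +\tfrac\lambda2\eps^2\alpha^2\bar z\,\mathrm e^2
 +\tfrac\lambda2\eps^3\alpha z^2\mathrm e^{-1}.
\]
The residual $\mathcal R(W^0)$ is a finite sum of terms
$\eps^kR_{k,j}\mathrm e^j$ with $k\geq-3$ and $k\equiv j\pmod2$. The
$R_{k,j}$ are smooth and independent of $N$. The singular coefficients
of its two parts are as follows.
\[
\begin{array}{c|c|c}
 &(P+2\lambda N\alpha^2)W^0&|W^0|^2W^0\\\hline
 \eps^{-3}&\lambda\alpha^3\mathrm e&\alpha^3\mathrm e\\[2pt]
 \eps^{-2}&2\lambda\alpha^2z+\lambda\alpha^2\bar z\,\mathrm e^2
          &2\alpha^2z+\alpha^2\bar z\,\mathrm e^2\\[2pt]
 \eps^{-1}&(i\alpha'+\lambda\alpha^2a-2i\partial_xa)\mathrm e
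           +\lambda\alpha z^2\mathrm e^{-1}
          &(\alpha^2(2a+\bar a)+2\alpha|z|^2)\mathrm e
           +\alpha z^2\mathrm e^{-1}
\end{array}
\]
By the choice of $a$, all $R_{k,j}$ with $k<0$ vanish. By \eqref{eq:z},
\[
 R_{0,0}=Pz-\lambda\bigl(4\alpha\Real a+\tfrac\lambda2\alpha^4
 +|z|^2\bigr)z=0 .
\]
Now solve $\mathcal Ta_1=-R_{1,1}$ and put
\[
 W=W^0+\eps^3a_1\mathrm e
 -\eps^4\sum_{j\neq0,1}\frac{R_{0,j}+\eps R_{1,j}}{j^2-j}\,\mathrm e^j .
\]
The added terms change $|W|^2W$ by
$\eps\alpha^2(2a_1+\bar a_1)\mathrm e+O(\eps^2)$. By
\eqref{eq:harmonic}, they change the residual by
\[
 \eps(\mathcal Ta_1)\mathrm e
 -\sum_{j\ne0,1}(R_{0,j}+\eps R_{1,j})\mathrm e^j+O(\eps^2).
\]
Since $R_{0,1}=R_{1,0}=0$ by parity, $\mathcal R(W)=O(\eps^2)$.
\end{proof}

The linearization at $W$ has a coefficient of size $N$, so Gronwall's
inequality would lose a factor $e^{CN}$. We use a weight $e^{sx}$
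instead. The shifted frequency lattice below follows
H\"ahner~\cite{Hahner}, and the norms built from the conjugated symbol
follow Haberman and Tataru~\cite{HT}.

Expand functions on $\mathcal C=\R\times(-\pi,3\pi)$ in the
exponentials $e^{i(\tau t+kx)}$, with $\tau\in\R$ and
$k\in\frac14+\frac12\Z$. For $s\geq1$, the operator
$P_s=e^{-sx}Pe^{sx}$ has a symbol of modulus
\[
 \mu(\tau,k)=|k^2-s^2-\tau-2isk|\geq2s|k|\geq s/2 .
\]
Let $\cX^\theta$ be the space with norm $\|\mu^\theta\hat v\|_{L^2}$,
normalized so that $\cX^0=L^2(\mathcal C)$. Then $P_s$ is an isometry
of $\cX^\theta$ onto $\cX^{\theta-1}$. The weight $\mu$ dominates both
$1+|\tau-k^2+s^2|$ and $1+|k|$, up to a constant. Conjugating by the
unitary group with symbol $e^{it(k^2-s^2)}$, and using Sobolev's
inequality in $t$ and then in $x$, we obtain
\begin{equation}\label{eq:embed}
 \cX^{1/2}\subset L^4(\mathcal C),\qquad
 \cX^{2/3}\subset L^6(\mathcal C)\cap C_b(\R;L^2_x),\qquad
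 \cX^1\subset L^2_tH^1_x .
\end{equation}
Fix $\zeta\in C_c^\infty(\mathcal C)$ equal to one on
$[0,T]\times\overline I$, and put
\[
 \mathcal Mv=\lambda\zeta\bigl(2(|W|^2-N\alpha^2)v+W^2\bar v\bigr).
\]

\begin{lemma}\label{lem:M}
For $N\geq8s$, the norm of $\mathcal M:\cX^{1/2}\to\cX^{-1/2}$ is at
most $Cs^{-1/2}$, where $C$ is independent of $s$ and $N$.
\end{lemma}

\begin{proof}
Let $v_1,v_2$ have norm at most one in $\cX^{1/2}$, so that
$\|v_l\|_{L^2}\leq Cs^{-1/2}$. Put $\varphi=Nx+N^2t$. By
Lemma~\ref{lem:wkb}, $\int(\mathcal Mv_1)\bar v_2$ is a sum of terms with
bounded coefficients, which are $O(s^{-1})$, and of terms
\begin{equation}\label{eq:forms}
 \sqrt N\int c\,e^{\pm i\varphi}v_1\bar v_2,\qquad
 \sqrt N\int c\,e^{i\varphi}\bar v_1\bar v_2,\qquad
 N\int c\,e^{2i\varphi}\bar v_1\bar v_2 .
\end{equation}
Each $c$ has compact support in $\mathcal C$ and satisfies
$|c|+|\partial_xc|+N^{-1}|\partial_tc|\leq C$. Let
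\[
 S=\{(\tau,k):|\tau|\leq N^2/8,\ |k|\leq N/8\}.
\]
Extend $c$ periodically in $x$ and convolve it with $N^3\psi(N^2t,Nx)$,
where $\psi$ is a Schwartz function of integral one with spectrum in
$[-\frac18,\frac18]^2$. This changes $c$ by $O(N^{-1})$ uniformly, and
the terms \eqref{eq:forms} by $O(s^{-1})$. We may thus assume that $c$
is bounded and has spectrum in $S$.

Write $v_l=v_l^\flat+v_l^\sharp$, with spectra in $S$ and outside $S$.
Outside $S$ we have $\mu\geq sN/4$. Indeed, either $|k|>N/8$, or
$|k^2-s^2-\tau|\geq N^2/8-N^2/64$. Hence
$\|v_l^\sharp\|_{L^2}\leq C(sN)^{-1/2}$.

In the first two terms of \eqref{eq:forms}, the pair
$(v_1^\flat,v_2^\flat)$ contributes zero, because the spatial
frequencies cannot sum to zero. The other pairs contribute at most
$C\sqrt N\,s^{-1/2}(sN)^{-1/2}=C/s$.

In the last term, the pair $(v_1^\sharp,v_2^\sharp)$ contributes at most
$C/s$. Each other pair contains a factor
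$ce^{2i\varphi}\overline{v_l^\flat}$, whose spectrum lies in
$(2N^2,2N)+2S$. On that set,
\[
 \mu\geq(7N/4)^2-s^2-9N^2/4\geq N^2/2 .
\]
This factor therefore has norm at most $Cs^{-1/2}N^{-1}$ in
$\cX^{-1/2}$, and the pair contributes at most $Cs^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sweep}]
Fix $s$ so that the bound in Lemma~\ref{lem:M} is at most $1/2$.
Constants may now depend on $s$. The inverse
$\mathcal S=(P_s-\mathcal M)^{-1}:\cX^{-1/2}\to\cX^{1/2}$ has norm at
most $2$. For $G\in L^2(\mathcal C)$, we have
$P_s\mathcal SG=G+\mathcal M\mathcal SG$, and hence
$\|\mathcal SG\|_{\cX^1}\leq CN\|G\|_{L^2}$. Interpolation and
\eqref{eq:embed} give
\begin{equation}\label{eq:S}
 \|\mathcal SG\|_{L^4}\leq C\|G\|_{L^2},\qquad
 \|\mathcal SG\|_{L^6}+\|\mathcal SG\|_{C_bL^2}
 \leq CN^{1/3}\|G\|_{L^2}.
\end{equation}
With $v=\mathcal SG$, consider the map
\[
 \Psi(G)=\zeta\Bigl[\lambda e^{sx}\bigl(2W|v|^2+\overline Wv^2\bigr)
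 +\lambda e^{2sx}|v|^2v-e^{-sx}\mathcal R(W)\Bigr]
\]
on the ball of radius $\varrho=N^{-3/4}$ in $L^2(\mathcal C)$. By
Lemma~\ref{lem:wkb} and \eqref{eq:S},
\[
 \|\Psi(G)\|_{L^2}\leq C(N^{1/2}\varrho^2+N\varrho^3+N^{-1})
 \leq CN^{-1},
\]
and $\Psi$ has Lipschitz constant at most
$C(N^{1/2}\varrho+N\varrho^2)\leq CN^{-1/4}$. For large $N$ it has a
fixed point. The corresponding $v\in\cX^1$ satisfies
$P_sv=\mathcal Mv+\Psi(G)$. Where $\zeta=1$, this says exactly that
$\mathcal R(W+e^{sx}v)=0$.

Thus $Y=e^{-iNX}(W+e^{sx}v)$ solves the cubic equation on
$(0,T)\times I$, and \eqref{eq:embed} gives its regularity. By
\eqref{eq:S}, $\|v\|_{C_bL^2}\to0$ as $N\to\infty$. Since
$\alpha(0)=\alpha(T)=0$, we obtain $Y(0)\to u_0$ and
$|Y(T)|\to|u(T,\cdot-X(T))|$ in $L^2(I)$. We conclude by \eqref{eq:far}.
\end{proof}

\subsection{Exact controllability}

\begin{proof}[Proof of Theorem~\ref{thm:cubic}]
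(i) By Lemma~\ref{lem:reach}(i) and its time reversal, short initial
and final intervals reduce the problem to endpoints that are finite sums
of eigenfunctions. These belong to $H_m$. On the remaining interval we
apply Theorem~\ref{thm:super}(iii) if $\lambda\neq0$, and
Theorem~\ref{thm:linear}(i) if $\lambda=0$. The concatenated solution
lies in $L^4(Q)$ by \eqref{eq:strichartz}.

(ii) The case $\lambda=0$ is contained in (i), so let $\lambda\ne0$.
After scaling, $\Om$ is either $I$ or $\R/2\pi\Z$ with $0\in\omega$.
In both cases $\Om\setminus\omega$ is a compact subset of $I$.

By Lemma~\ref{lem:reach}(i) and then (ii), every state of some nonempty
open set $\mathcal O\subset H$ is reachable from $y_0$ in time less
than $T/4$. By Lemma~\ref{lem:reach}(ii) at zero and time reversal,
every state of a ball $\mathcal O'$ centered at zero can be steered to
zero in time less than $T/8$. Choose
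$u_0\in\mathcal O\cap C_c^\infty(I)$, and $\chi\in C_c^\infty(I;[0,1])$
equal to one near $\operatorname{supp}u_0\cup(\Om\setminus\omega)$.
Let $Y$ be given by Proposition~\ref{prop:sweep} for the time $T/8$,
and set $y=\chi Y$. Then
\[
 Py-\lambda|y|^2y
 =-2\chi'\partial_xY-\chi''Y+\lambda(\chi-\chi^3)|Y|^2Y .
\]
The right side is square integrable and vanishes outside $\omega$, so
$y$ is a controlled trajectory. For small $\eta$, it starts in
$\mathcal O$ and ends in $\mathcal O'$.

Hence every $y_0\in H$ can be steered to zero in time less than $T/2$.
Applying this to $\overline{y_1}$ and reversing time, we steer zero to
$y_1$ in time less than $T/2$. Between the two pieces the state rests
at zero.
\end{proof}

\appendix
\section{Verification of the geometric assumptions}\label{app:geometry}

We go through the cases of Example~\ref{ex:geometry}.

\medskip
\emph{The resolvent estimate in \textup{(i)} and \textup{(ii)}.}
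There is a smooth real vector field $X$ on $\overline\Om$ such that
$X\cdot\nu\leq0$ on $\partial\Om$ and the symmetric part of $\nabla X$
is positive definite on $K_\omega$. Under \eqref{eq:phase}, take
$X=\chi\nabla\psi$, where the cutoff $\chi$ equals one near $K_\omega$
and is supported where \eqref{eq:phase} holds. In (ii), take
$X=\chi(x)(x-x_0)$, where $\chi\geq0$ equals one near $K_\omega$ and
vanishes on $\Gamma$. On an interval or circle parametrized by $[0,l]$,
pass from $X=x$ to $X=x-l$ within a subinterval of $\omega$.

For $u\in D(A)$, $\tau\geq1$ and $F=(A-\tau)u$, Rellich's identity reads
\begin{align*}
 \Real\langle F,2X\cdot\nabla u+(\operatorname{div}X)u\rangle
 ={}&2\Real\int_\Om\nabla X(\nabla u,\nabla\bar u)
 +\Real\int_\Om\bar u\,\nabla u\cdot\nabla\operatorname{div}X\\
 &-\int_{\partial\Om}(X\cdot\nu)|\partial_\nu u|^2 .
\end{align*}
Let $\eta$ be a smooth cutoff that vanishes near $K_\omega$ and equals
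one outside a neighborhood on which $\nabla X$ is uniformly positive.
The identity gives
\[
 \|\nabla u\|^2\leq C\bigl(\|\eta\nabla u\|^2+\|F\|^2+\|u\|^2\bigr).
\]
Testing the equation with $\eta^2u$ and with $u$ gives
\[
 \|\eta\nabla u\|^2\leq C\tau\|u\|_{L^2(\omega)}^2+C\|F\|^2,\qquad
 \tau\|u\|^2\leq\|\nabla u\|^2+\|F\|\,\|u\| .
\]
For large $\tau$ we conclude that
\begin{equation}\label{eq:half}
 \tau\|u\|^2\leq C\tau\|u\|^2_{L^2(\omega)}+C\|F\|^2,
\end{equation}
which implies \eqref{eq:res}.

\medskip
\emph{The resolvent estimate in \textup{(iii)} and \textup{(iv)}.}
In (iii), finite-energy waves satisfy
$\|\partial_tw(0)\|^2\leq C\int_0^{T_0}\|\partial_tw\|^2_{L^2(\omega)}\dd t$
for some $T_0$. This is known when every generalized geodesic meets
$\omega$ within a fixed time and none has contact of infinite order
with the boundary~\cite{RT,BLR}. The function $e^{it\sqrt\tau}u$ solves
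the wave equation with source $e^{it\sqrt\tau}F$. It differs by
$O(\|F\|)$ in energy norm from the free wave with the same data, and
\eqref{eq:half} follows. In (iv), Dyatlov
et~al.~\cite[Theorem~2]{DJN} proved that, for large $\tau$,
\[
 \|u\|\leq C\|u\|_{L^2(\omega)}+C\tau^{-1/2}(\log\tau)\|(A-\tau)u\|.
\]

\medskip
\emph{Unique continuation in \textup{(i)} and \textup{(ii)}.}
Let $p$ be as in Assumption~\ref{ass:ucp}. In (i) we use the Carleman
estimates of \cite[Propositions~2.8 and~2.11, Section~2.5]{ZL}. With
$\kappa=s/[t(T-t)]$, they give positive weights
$\theta,\vartheta\leq e^{-c\kappa}$ such that, for large $s$ and smooth
Dirichlet functions $v$,
\[
 \int_Q\kappa^3\theta^2|v|^2
 \leq C\int_Q\theta^2|Pv|^2+C\int_{Q_\omega}\kappa^3\vartheta^2|v|^2,
\]
where $C$ is independent of $s$. Finite eigenfunction sums with smooth
coefficients approximate $p$ and $Pp$ simultaneously in $L^2(Q)$, so the
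estimate holds for $v=p$. Since $\kappa\geq4s/T^2$, a large $s$ forces
$p=0$.

In (ii), let $J\Subset(0,T)$ be an open interval. The Carleman estimate
of Baudouin and Puel~\cite{BP} gives a continuous function $\varphi>0$
on $J\times\overline\Om$ such that, for large $s$,
\[
 s^3\int_{J\times\Om}e^{-2s\varphi}|v|^2
 \leq C\int_{J\times\Om}e^{-2s\varphi}|Pv|^2
\]
whenever $v\in C^1(\overline J;D(A))$ and $\partial_\nu v=0$ near
$\Gamma$. The time mollifications of $p$ have these properties. Passing
to the limit and taking $s$ large gives $p=0$ on $J\times\Om$, and
hence on $Q$.

\end{document}
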